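\documentclass{amsart}
\usepackage{amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbf A}
\newcommand{\I}{\mathbf I}
\newcommand{\J}{\mathbf J}
\newcommand{\db}{\overline\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Calder\'on problem with unbounded skew-symmetric part]{The Calder\'on problem in the plane with unbounded skew-symmetric part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness in Calder\'on's inverse problem for planar operators $-\nabla\cdot\left((\A+h\J)\nabla\ \right)$. Here $\A$ is a bounded measurable uniformly positive matrix, $\J$ is the rotation by a right angle and $h$ is in $BMO$ or, away from the boundary, only in $L^2$. The Dirichlet-to-Neumann map determines $\A$ and $h$ up to a quasiconformal change of variables, and exactly when $\A$ is scalar. In particular, it determines compactly supported divergence-free drifts in $H^{-1}$. The space $L^2$ is optimal: a vortex whose stream function fails to be square integrable near a circle hides everything inside that circle.
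\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz domain in $\R^2=\C$ and $\A$ a real symmetric measurable matrix with
\begin{equation}\label{E:ell}
\lambda|\xi|^2\le \A(z)\xi\cdot\xi\le\lambda^{-1}|\xi|^2,\quad \xi\in\R^2,
\end{equation}
for some $0<\lambda\le 1$. Given a real function $h$, we study the equation
\begin{equation}\label{E:eq}
\nabla\cdot(\gamma\nabla u)=0,\qquad \gamma=\A+h\J,\qquad \J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
In electrostatics $h$ is the Hall conductivity. In heat transfer it is the stream function of an incompressible flow, since \eqref{E:eq} is the same as
\begin{equation}\label{E:drift}
-\nabla\cdot(\A\nabla u)+\mathbf b\cdot\nabla u=0,\qquad \mathbf b=\J\nabla h.
\end{equation}
When $h$ is bounded, each $f$ in $H^1(\R^2)$ gives a unique solution $u$ in $f+H^1_0(\Omega)$. The boundary measurements are encoded in the Dirichlet-to-Neumann map
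\begin{equation}\label{E:DN}
\Lambda_\gamma(f,\varphi)=\int_\Omega\gamma\nabla u\cdot\nabla\varphi,\qquad \varphi\in C_0^\infty(\R^2),
\end{equation}
which depends only on the boundary values of $f$ and $\varphi$. The problem of Calder\'on \cite{C} is to recover $\gamma$ from $\Lambda_\gamma$. A change of variables $T$ fixing the boundary does not alter the measurements, but it replaces $\gamma$ by
\begin{equation*}
T_*\gamma=\frac{DT\,\gamma\, DT^{\top}}{\det DT}\circ T^{-1}=T_*\A+(h\circ T^{-1})\,\J .
\end{equation*}
So the most one can expect is to recover $\gamma$ up to such a map.

For $h=0$ and $\A=\sigma\I$, uniqueness was proved by Nachman \cite{N} for $\sigma$ in $W^{2,p}$, $p>1$, by Brown and Uhlmann \cite{BU} for $\sigma$ in $W^{1,p}$, $p>2$, and by Astala and P\"aiv\"arinta \cite{AP} for all measurable $\sigma$ satisfying \eqref{E:ell}. Isothermal coordinates reduce symmetric matrices to the scalar case \cite{Sy,ALP1}. For recent work with local data see \cite{Loc}. In three dimensions, bounded measurable scalar conductivities are not determined by their measurements \cite{OAI}.

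Less is known for unbounded coefficients. Astala, Lassas and P\"aiv\"arinta \cite{ALP2} proved uniqueness for scalar $\sigma$ when $\sigma+\sigma^{-1}$ is double exponentially integrable, and for symmetric matrices with exponentially integrable ellipticity and a further condition on the determinant. They also showed that for symmetric matrices exponential integrability is essentially necessary. Nachman, Regev and Tataru \cite{NRT} treated the case $\nabla\log\sigma\in L^2$. All these results concern $h=0$.

For the convection equation \eqref{E:drift} with $\A=\I$, Cheng and Yamamoto \cite{CY} proved uniqueness for drifts in $L^p$, $p>2$, not necessarily divergence-free. See \cite{Ta} for reconstruction and \cite{IUY} for general operators with regular coefficients. For an incompressible flow, their hypothesis means that $h$ is in $W^{1,p}$, so $h$ is H\"older continuous. The direct problem allows much rougher flows. Its scale invariant class is $h\in BMO$ \cite{SSSZ}, and \eqref{E:eq} makes sense for $u$ in $H^1$ as soon as $h$ is in $L^2$ \cite{Z}. This leaves the following question.

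\emph{How singular can the skew-symmetric part of $\gamma$ be, if it is still to be determined by boundary measurements?}

We show that the answer is $L^2$. To state the result, let $BMO(\Omega)$ be the space of restrictions to $\Omega$ of functions in $BMO(\R^2)$. For $h$ in $BMO(\Omega)$ the Dirichlet problem is uniquely solvable in $H^1(\Omega)$, and \eqref{E:DN} defines $\Lambda_\gamma$. We call $h$ \emph{admissible} if it is in $L^2(\Omega)$ and agrees near $\partial\Omega$ with a function in $BMO(\Omega)$.

For $h$ in $L^2$ one works with approximation solutions, as in Zhikov \cite{Z}. A \emph{regularization} of an admissible $h$ is a sequence $h_n$ in $BMO(\Omega)$ that converges to $h$ in $L^2(\Omega)$ and equals $h$ outside a fixed compact subset of $\Omega$. We say that $\Lambda$ is \emph{a Dirichlet-to-Neumann map of $\gamma$} if, for some regularization,
\begin{equation*}
\Lambda(f,\varphi)=\lim_{n\to\infty}\Lambda_{\A+h_n\J}(f,\varphi)\quad\text{for all } f\in H^1(\R^2),\ \varphi\in C_0^\infty(\R^2).
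\end{equation*}
At least one such map always exists. If the Dirichlet problem has only one solution in $H^1(\Omega)$, then $\Lambda$ is unique and is given by \eqref{E:DN}. This is the case when $h$ is in $BMO(\Omega)$ and, for $\A=\I$, when $h$ is exponentially integrable \cite{Su}.

\begin{theorem}\label{T:1}
Let $\gamma=\A+h\J$ and $\wt\gamma=\wt\A+\wt h\J$, where $\A$, $\wt\A$ satisfy \eqref{E:ell} and $h$, $\wt h$ are admissible. Assume that $\gamma$ and $\wt\gamma$ have a Dirichlet-to-Neumann map in common. Then there is a quasiconformal map $T$ of the plane, equal to the identity outside $\Omega$, such that
\begin{equation*}
\wt\A=T_*\A\quad\text{and}\quad \wt h\circ T=h\quad\text{a.e. in }\Omega.
\end{equation*}
If $\A$ and $\wt\A$ are scalar, then $\A=\wt\A$ and $h=\wt h$ a.e. in $\Omega$.
\end{theorem}

No smallness is assumed, and the theorem covers all $h$ in $BMO(\Omega)$. For an application to flows, let $\Omega$ be simply connected and let $\mathbf b$ be a divergence-free field in $H^{-1}(\R^2)$ with compact support in $\Omega$. Then $\mathbf b=\J\nabla h$ for some $h$ in $L^2$ with compact support in $\Omega$. For $\A=\I$, the map $\Lambda$ is the usual one, $u|_{\partial\Omega}\mapsto\partial_\nu u$, and by Theorem \ref{T:1} it determines $\mathbf b$. Since $BV\subset L^2$ in the plane, this includes divergence-free fields in $L^1$ and divergence-free measures.

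The next result shows that square integrability cannot be relaxed.

\begin{theorem}\label{T:2}
Let $\Omega=\{|z|<2\}$. Let $\kappa$ be a real measurable function on $(1,2)$ that is bounded on $(1+\delta,2)$ for each $\delta>0$, vanishes near $2$ and is not in $L^2(1,2)$. Set $\kappa_n=\max\{-n,\min\{\kappa,n\}\}$ and
\begin{equation*}
\gamma_n=\I+\kappa_n(|z|)\J\ \text{ for }1<|z|<2,\qquad \gamma_n=\A+h\J\ \text{ for }|z|<1,
\end{equation*}
where $\A$ satisfies \eqref{E:ell} and $h$ is bounded. Then $\Lambda_{\gamma_n}(f,\varphi)$ converges for all $f$ and $\varphi$, and the limit does not depend on $\A$ or $h$.
\end{theorem}

For example, $\kappa(r)=(r-1)^{-1/2}$ near $r=1$ gives a stream function in weak $L^2$, and its truncations converge in $L^p$ for every $p<2$. More generally, the unbounded part of any function outside $L^2$ can be rearranged into the form $\kappa(|z|)$. Hence no rearrangement invariant space that is not contained in $L^2$ can replace $L^2$ in Theorem \ref{T:1}. The mechanism is known in physics: a rapidly rotating fluid acts as a perfect conductor \cite{Li}.

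The outline of the proof of Theorem \ref{T:1} is that of \cite{AP}. From there we take the exponentially growing solutions, their factorization through quasiconformal maps, the $\db$ equation in the spectral parameter and the final topological argument. The idea of estimating the inverses of those maps is in \cite{AP,ALP2}. For bounded $h$ these methods adapt with few changes, the only difference being that the Beltrami coefficient is complex. For unbounded $h$ the Beltrami equation degenerates, with distortion comparable to $1+h^2$. For $h$ in $BMO$ this distortion need not be exponentially integrable, so it lies in the range of the counterexamples of \cite{ALP2}.

The main new step is Lemma \ref{L:asymp}, which gives the high frequency asymptotics using only the integrability of the distortion. It replaces the Neumann series of \cite{AP,ALP2} by an averaging argument based on the divergence structure of Jacobians, in the spirit of \cite{Mur}. We also need two known properties of Jacobians.

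\begin{proposition}\label{P:1}
\emph{(i)} If $g\in BMO(\R^2)$ and $f,\varphi\in C_0^\infty(\R^2)$, then
\begin{equation*}
\Big|\int g\,\J\nabla f\cdot\nabla\varphi\,\Big|\le C\|g\|_{BMO}\|\nabla f\|_{L^2}\|\nabla\varphi\|_{L^2}.
\end{equation*}
\emph{(ii)} If $\psi_n:\R^2\to\R^2$ is bounded in $H^1_{loc}$ and $\det D\psi_n\ge0$, then $\det D\psi_n$ is bounded in $L\log L$ on each disc. In particular, it is locally equi-integrable.
\end{proposition}

Part (i) combines \cite{CLMS} with the duality theorem of \cite{FS}. We use it as in \cite{EH,Su}, to apply the Lax--Milgram lemma. Part (ii) is due to M\"uller \cite{Mu}.

The following facts can be found in \cite{AIM}. A map $F\in H^1_{loc}$ is quasiregular if $|DF|^2\le C\det DF$ a.e. A nonconstant quasiregular map is a holomorphic function of a quasiconformal map. It is therefore open and discrete, it obeys the argument principle, and preimages of null sets are null. Quasiconformal changes of variables preserve null sets, $H^1_{loc}$ and quasiregularity, and the usual chain rule and change of variables formula hold for them. We call a homeomorphism $\phi$ of $\C$ \emph{principal} if it is holomorphic for $|z|>1$ and $\phi(z)-z\to0$ at infinity. By Koebe's theorem and the maximum principle, such a map satisfies
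\begin{equation}\label{E:koebe}
|\phi(z)-z|\le 3/\max\{1,|z|\}.
\end{equation}

Theorems \ref{T:1} and \ref{T:2} are proved in Sections \ref{S:2} and \ref{S:3}. We write $B_r(z)$ for an open disc, $B_r=B_r(0)$ and $\widehat\C=\C\cup\{\infty\}$. Constants $N$ depend only on $\lambda$. Constants $C$ may depend on other fixed quantities, but not on the index $n$ unless we say so. Objects attached to $\wt\gamma$ carry a tilde.

\section{Proof of Theorem \ref{T:1}}\label{S:2}

After a dilation, $\overline\Omega\subset B_1$. Extend $\A$ and $\wt\A$ by $\I$ outside $\Omega$. Our first task is to transfer the hypothesis from $\partial\Omega$ to $\partial B_2$ and to bounded coefficients.

Call $g\in L^4_{loc}(\R^2)$ \emph{form bounded} if
\begin{equation*}
\Big|\int g\,\J\nabla f\cdot\nabla\varphi\,\Big|\le C\|f\|_{H^1}\|\varphi\|_{H^1},\qquad f,\varphi\in C_0^\infty(\R^2).
\end{equation*}
Functions in $BMO(\R^2)$ are form bounded, by Proposition \ref{P:1} and the John--Nirenberg inequality. If $g$ is form bounded and $\chi\in C_0^\infty$, then $\chi g$ is form bounded, because
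\begin{equation*}
\int\chi g\,\J\nabla f\cdot\nabla\varphi=\int g\,\J\nabla f\cdot\nabla(\chi\varphi)-\int g\varphi\,\J\nabla f\cdot\nabla\chi
\end{equation*}
and $H^1\subset L^4$.

For form bounded $g$, the form $\mathcal B(f,\varphi)=\int(\A+g\J)\nabla f\cdot\nabla\varphi$ extends continuously to $H^1\times H^1$. It is still given by the integral when $\varphi\in C_0^\infty$, and $\mathcal B(f,f)\ge\lambda\|\nabla f\|_{L^2}^2$. Hence the Dirichlet problem is uniquely solvable in $H^1$ on every bounded open set $O$. Moreover, suppose that $d\in H^1_0(O)$ solves the equation in $O\setminus E$, with $E$ compact, and let $\zeta\in C_0^\infty(\R^2\setminus E)$. Then
\begin{equation}\label{E:cacc}
\|\zeta d\|_{H^1}\le C\|d\|_{L^4(O)}.
\end{equation}
Indeed, $\mathcal B(d,\zeta^2d)=0$, and
\begin{equation*}
\mathcal B(d,\zeta^2d)=\int\zeta^2\A\nabla d\cdot\nabla d+2\int\zeta d\,(\A+g\J)\nabla d\cdot\nabla\zeta
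\end{equation*}
holds for smooth $d$ and extends to $H^1$ by continuity. H\"older's inequality gives \eqref{E:cacc}.

Let $h_n$ and $\wt h_n$ be regularizations of $h$ and $\wt h$. Write $\gamma_n=\A+h_n\J$ and $\Lambda_n=\Lambda_{\gamma_n}$. Choose a compact $E\subset\Omega$ outside which $h_n=h$ and $\wt h_n=\wt h$ for all $n$, and fix $\eta\in C_0^\infty(B_1\setminus E)$ equal to $1$ near $\partial\Omega$. Let $u_n$ be the solution for $\gamma_n$ in $\Omega$ with boundary values $f$. Since $\gamma_n\nabla(\eta f)=\gamma_1\nabla(\eta f)$ in $\Omega$, testing with $u_n-\eta f$ gives
\begin{equation}\label{E:unif}
\|u_n\|_{H^1(\Omega)}\le C\|f\|_{H^1}.
\end{equation}
Thus the solution operators converge weakly along a subsequence. The limits solve \eqref{E:eq}, because $\gamma_n\to\gamma$ in $L^2$. Regularizations exist, as one sees by truncating $h$ minus a $BMO$ function. This proves the assertions about $\Lambda$ made before Theorem \ref{T:1}. From now on the regularizations are those for which $\Lambda_n$ and $\wt\Lambda_n$ have the same limit $\Lambda$.

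\begin{lemma}\label{L:strong}
The forms $\Theta_n=\wt\Lambda_n-\Lambda_n$ are bounded on $H^1(\R^2)\times H^1(\R^2)$ uniformly in $n$, and $\|\Theta_n(f,\cdot)\|_{H^{-1}}\to0$ for every $f$ in $H^1(\R^2)$.
\end{lemma}

\begin{proof}
The function $d=u_n-u_m$ is in $H^1_0(\Omega)$ and solves the equation for $\gamma_1$ in $\Omega\setminus E$. Take $\zeta\in C_0^\infty(\R^2\setminus E)$ equal to $1$ near the support of $\eta$. Then
\begin{equation*}
(\Lambda_n-\Lambda_m)(f,\varphi)=\int_\Omega\gamma_1\nabla(\zeta d)\cdot\nabla(\eta\varphi).
\end{equation*}
Since $\zeta d$ extends by zero to a function in $H^1(\R^2)$, Proposition \ref{P:1} and \eqref{E:cacc} give
\begin{equation*}
|(\Lambda_n-\Lambda_m)(f,\varphi)|\le C\|u_n-u_m\|_{L^4(\Omega)}\|\varphi\|_{H^1}.
\end{equation*}
Letting $m\to\infty$ and using \eqref{E:unif}, we see that $\Lambda_n-\Lambda$ is uniformly bounded on $H^1\times H^1$. By Rellich's theorem, the same inequality shows that $(\Lambda_n-\Lambda)(f,\cdot)$ is precompact in $H^{-1}$. It converges to zero in the sense of distributions, and hence in norm. The same holds for $\wt\Lambda_n-\Lambda$.
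\end{proof}

\begin{lemma}\label{L:reduction}
The functions $h$ and $\wt h$ have extensions to $\R^2$ that are the a.e. limits of bounded functions $h_n$ and $\wt h_n$, vanishing outside $B_1$, with the following properties.
\begin{enumerate}
\item[(a)] $K=1+\sup_n(h_n^2+\wt h_n^2)$ is locally integrable.
\item[(b)] Let $f_n$ be a uniformly convergent sequence of smooth functions on $\partial B_2$. If $u_n$ and $\wt u_n$ are the solutions in $B_2$ for $\A+h_n\J$ and $\wt\A+\wt h_n\J$ with boundary values $f_n$, then $u_n-\wt u_n\to0$ in $L^2(B_2\setminus\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from the given regularizations. For $f,\varphi\in C_0^\infty(\R^2)$, write
\begin{equation*}
\Lambda_n(f,\varphi)=\int_\Omega\gamma_n\nabla f\cdot\nabla\varphi+\int_\Omega\gamma_n\nabla(u_n-f)\cdot\nabla\varphi.
\end{equation*}
Since $u_n-f\in H^1_0(\Omega)$, the last term is at most $C_n\|f\|_{H^1}\|\varphi\|_{H^1}$. Subtracting the same formula for $\wt\Lambda_n$ and using Lemma \ref{L:strong}, we find that $(\wt h_n-h_n)1_\Omega$ is form bounded for each $n$.

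Let $g\in BMO(\R^2)$ extend $h_1$, and let $\chi\in C_0^\infty(B_1)$ equal $1$ on $\Omega$. Extend all of $h$, $\wt h$, $h_n$ and $\wt h_n$ by $\chi g$ outside $\Omega$. The function $(h_n-h_1)1_\Omega$ is supported in $E$, so it is a $BMO$ function times a cutoff. Hence the extended $h_n$ is form bounded, and then so is the extended $\wt h_n$.

Fix $f\in C_0^\infty(\R^2\setminus\overline B_1)$. Let now $u_n,\wt u_n\in f+H^1_0(B_2)$ be the solutions in $B_2$ for $\gamma_n$ and $\wt\gamma_n$. They are bounded in $H^1$, because the matrices equal $\I$ on the support of $f$. By \eqref{E:cacc} applied to $u_n-u_m$, the sequence $\eta u_n$ is precompact in $H^1$. Define $w_n$ to be $u_n$ outside $\Omega$ and, in $\Omega$, the solution for $\wt\gamma_n$ with boundary values $u_n$. For $\varphi\in C_0^\infty(B_2)$,
\begin{equation*}
\int\wt\gamma_n\nabla(w_n-\wt u_n)\cdot\nabla\varphi=\int\wt\gamma_n\nabla w_n\cdot\nabla\varphi-\int\gamma_n\nabla u_n\cdot\nabla\varphi=\Theta_n(\eta u_n,\varphi).
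\end{equation*}
By Lemma \ref{L:strong} and precompactness, the right side tends to zero in $H^{-1}$. Coercivity gives $w_n-\wt u_n\to0$ in $H^1_0(B_2)$. Thus $u_n-\wt u_n\to0$ in $L^2(B_2\setminus\Omega)$.

For fixed $n$, truncate $h_n$ at height $m$. The corresponding solutions with boundary values $f$ are bounded in $H^1(B_2)$. As $m\to\infty$, every weak limit solves the problem for $\gamma_n$ and so equals $u_n$. The convergence is strong in $L^2$. The same is true for $\wt h_n$. By a diagonal choice of $m=m(n)$, we obtain bounded functions, again called $h_n$ and $\wt h_n$, that converge to $h$ and $\wt h$ in $L^2$ and satisfy (b) for all constant sequences $f_n=f$ taken from a countable dense subset of $C(\partial B_2)$. The maximum principle then gives (b) in general. Passing to a subsequence gives a.e. convergence and (a).
\end{proof}

From here on, $h_n$ and $\wt h_n$ are the functions in Lemma \ref{L:reduction}.

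We next construct exponentially growing solutions, following \cite{AP}. Until the end of Lemma \ref{L:W}, $\gamma=\A+h\J$ denotes any matrix with $h$ bounded and $\gamma=\I$ outside $B_1$. We say that $F=u+iv\in H^1_{loc}$ is \emph{$\gamma$-holomorphic} if
\begin{equation}\label{E:CR}
\nabla v=\J\gamma\nabla u .
\end{equation}
These functions form a real vector space that contains the complex constants. In a disc, their real parts are exactly the solutions of \eqref{E:eq}. Since $\det DF=\A\nabla u\cdot\nabla u$, we have
\begin{equation}\label{E:dist}
|DF|^2\le N(1+h^2)\det DF,
\end{equation}
so they are quasiregular. In particular, $u$ and $v$ satisfy the maximum and minimum principles. Also, if $F$ is $\gamma$-holomorphic near a closed disc and has no zeros on its boundary, then its winding number along that boundary is nonnegative. It is zero only if $F$ has no zeros in the disc.

Set $\sigma=\sqrt{\det\A}$ and $\mathcal I=\sigma^{-1}\A\J$. Then $\mathcal I^2=-\I$. By the measurable Riemann mapping theorem, there is a principal quasiconformal map $\Phi$ with
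\begin{equation}\label{E:iso}
D\Phi\,\mathcal I=\J\,D\Phi\quad\text{a.e.}
\end{equation}
It depends only on $\A$, it is the identity when $\A$ is scalar, and $\Phi_*\gamma=(\sigma\I+h\J)\circ\Phi^{-1}$. A computation with \eqref{E:CR} shows that $F$ is $\gamma$-holomorphic if and only if $F_0=F\circ\Phi^{-1}$ satisfies
\begin{equation}\label{E:beltrami}
\db F_0=(\mu\circ\Phi^{-1})\,\overline{\partial F_0},\qquad \mu=\frac{1-\sigma-ih}{1+\sigma+ih}.
\end{equation}
Note that $\|\mu\|_{L^\infty}<1$.

\begin{lemma}\label{L:CGO}
For $k,a\in\C$ there is a unique $\gamma$-holomorphic function $F_{k,a}$ in $\C$ with $e^{-kz}F_{k,a}\to a$ at infinity. It is real-linear in $a$, and $k\mapsto e^{-kz}F_{k,a}$ is smooth with values in $C(\widehat\C)\cap H^1_{loc}$. If $a\ne0$, then $F_{k,a}$ has no zeros. If also $k\neq0$, then
\begin{equation*}
F_{k,a}=ae^{k\phi_{k,a}}
\end{equation*}
with $\phi_{k,a}$ a principal quasiconformal map.
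\end{lemma}

\begin{proof}
Suppose that $F$ is $\gamma$-holomorphic, $F\not\equiv0$ and $e^{-kz}F\to0$. The function $e^{-kz}F$ is holomorphic for $|z|>1$ and has a zero of finite order at infinity. So $F$ has negative winding number along large circles, which is impossible. This proves uniqueness.

Since $\Phi(z)-z\to0$, for existence it suffices to solve \eqref{E:beltrami}. Its coefficient $\mu_0=\mu\circ\Phi^{-1}$ vanishes outside $B_4$. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms, so that $\db\mathcal Cg=g$ and $\partial\mathcal Cg=\mathcal Sg$. Choose $p>2$ with $\|\mu_0\|_{L^\infty}\|\mathcal S\|_{L^p\to L^p}<1$. For $g\in L^p(B_4)$, the function $F_0=e^{kz}(a+\mathcal Cg)$ solves \eqref{E:beltrami} exactly when
\begin{equation*}
g-\mu_0\,e^{\overline{kz}-kz}\,\overline{(\mathcal Sg+k\,\mathcal Cg)}=\mu_0\,e^{\overline{kz}-kz}\,\overline{ka}.
\end{equation*}
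The real-linear operator on the left is a compact perturbation of an invertible operator on $L^p(B_4)$. It is injective by the uniqueness just proved, so it is invertible. It depends smoothly on $k$ in the operator norm, which gives the smoothness in $k$.

If $a\ne0$, then $F_{k,a}$ has winding number zero along large circles and so has no zeros. Hence $a^{-1}e^{-kz}F_{k,a}$ has a continuous logarithm $\ell$ on $\widehat\C$ with $\ell(\infty)=0$. Set $\phi_{k,a}=z+\ell/k$. This map has the same distortion as $F_{k,a}$, so it is quasiregular. By the argument principle it takes each value exactly once.
\end{proof}

By linearity we can write
\begin{equation*}
F_{k,a}(z)=aP(z,k)+\overline aQ(z,k),\qquad P=e^{kz}m_1,\quad Q=e^{kz}m_2,
\end{equation*}
where $m_1(\infty,k)=1$ and $m_2(\infty,k)=0$. Set $W^\pm=P\pm\overline Q$. Then
\begin{equation}\label{E:FW}
F_{k,a}=\re(aW^+)+i\im(aW^-).
\end{equation}

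\begin{lemma}\label{L:W}
There are continuous functions $\delta^\pm(z,k)$ with $W^\pm=e^{\delta^\pm}$ and $\delta^\pm(z,0)=0$. For each $z$, each $k\ne0$ and each sign, there is $a$ with $|a|=1$ and
\begin{equation}\label{E:delta}
\delta^\pm(z,k)=k\,\phi_{k,a}(z).
\end{equation}
Moreover, there is a function $\tau(k)$ with $|\tau(k)|\le e^{3|k|}$ such that
\begin{equation}\label{E:dbar}
\partial_{\overline k}W^\pm=\pm\tau\,\overline{W^\pm}.
\end{equation}
\end{lemma}

\begin{proof}
Since $F_{k,a}$ has no zeros for $a\ne0$, we have $|m_1|\ne|m_2|$ everywhere. By continuity, $|m_2|<|m_1|$. Let $\log m_1$ be the continuous logarithm on $\widehat\C\times\C$ that vanishes at $z=\infty$, and let $\Log$ denote the principal branch. Define
\begin{equation*}
\delta^\pm=kz+\log m_1+\Log(1\pm\overline Q/P).
\end{equation*}
For $k=0$ we have $F_{0,a}=a$, so $\delta^\pm(z,0)=0$. For $|a|=1$ and $k\ne0$,
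\begin{equation*}
k\phi_{k,a}=kz+\log m_1+\Log(1+\overline a^{\,2}Q/P),
\end{equation*}
because both sides are continuous logarithms of $F_{k,a}/a$ and their difference tends to zero at infinity. Choosing $a$ with $\overline a^{\,2}Q=\pm\overline Q$ at the given point yields \eqref{E:delta}.

Let $\overline{\tau(k)}=\lim_{z\to\infty}zm_2(z,k)$. By \eqref{E:koebe}, $|m_2|\le e^{3|k|}$, and Cauchy's estimate gives the bound for $\tau$. With $k=k_1+ik_2$, the function
\begin{equation*}
\tfrac12\big(\partial_{k_1}F_{k,a}+\partial_{k_2}F_{k,ia}\big)=a\,\partial_{\overline k}P+\overline a\,\partial_kQ=e^{kz}\big(a\,\partial_{\overline k}m_1+\overline a\,(zm_2+\partial_km_2)\big)
\end{equation*}
is $\gamma$-holomorphic and equals $e^{kz}(\overline{a\tau}+o(1))$ at infinity. By uniqueness it is $\overline{a\tau}P+a\tau Q$. Hence $\partial_{\overline k}P=\tau Q$ and $\partial_kQ=\overline\tau P$, which gives \eqref{E:dbar}.
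\end{proof}

We apply these constructions to $\gamma_n=\A+h_n\J$ and obtain $F^n_{k,a}$, $\phi^n_{k,a}$, $W_n^\pm$, $\delta_n^\pm$ and $\tau_n$. The map $\Phi$ does not depend on $n$. We need estimates that depend on $h_n$ only through $K$. First, \eqref{E:koebe} and \eqref{E:delta} give
\begin{equation}\label{E:rough}
|\delta_n^\pm(z,k)-kz|\le3|k|.
\end{equation}
Second, let $\psi=(\phi^n_{k,a})^{-1}$. In the plane, a map and its inverse have the same distortion at corresponding points. So \eqref{E:dist} and a change of variables give
\begin{equation}\label{E:energy}
\int g(\psi)\,|D\psi|^2\le N\int g\,K\qquad\text{for all Borel } g\ge0 .
\end{equation}
Together with \eqref{E:koebe}, this shows that the maps $\psi$ are bounded in $H^1_{loc}$, uniformly in $n$, $k$ and $a$. Third, we use a weighted form of Lebesgue's oscillation lemma.

\begin{lemma}\label{L:osc}
Let $y\in H^1_{loc}(\C)$ be real and continuous, and suppose that it satisfies the maximum and minimum principles in every disc. If $|\nabla y|\le K_0^{1/2}G$, then for $r\le1/2$,
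\begin{equation*}
\Big(\osc_{B_r(z)}y\Big)^2\le\frac{C}{\log(1/r)}\Big(\sup_{\rho\le1}\fint_{B_\rho(z)}K_0\Big)\int_{B_1(z)}G^2,
\end{equation*}
with $C$ an absolute constant.
\end{lemma}

\begin{proof}
Let $j\ge1$ be an integer with $r\le2^{-j}$, and let $S_j=B_{2^{1-j}}(z)\setminus B_{2^{-j}}(z)$. For a.e. $\rho\in(2^{-j},2^{1-j})$, the oscillation is at most $\int_{\partial B_\rho(z)}|\nabla y|$. Averaging in $\rho$ and applying the Cauchy--Schwarz inequality,
\begin{equation*}
\Big(\osc_{B_r(z)}y\Big)^2\le4^j\int_{S_j}K_0\int_{S_j}G^2 .
\end{equation*}
Summing over these $j$ gives the lemma.
\end{proof}

We now come to the main step.

\begin{lemma}\label{L:asymp}
For each $\e>0$ there is $R$ such that $\|\phi^n_{k,a}-\Phi\|_{L^\infty(\C)}\le\e$ whenever $|a|=1$, $|k|\ge R$ and $n\ge R$.
\end{lemma}

\begin{proof}
Arguing by contradiction and relabeling, it suffices to show the following. If $\rho_n=|k_n|\to\infty$ and $|a_n|=1$, then a subsequence of $\phi_n=\phi^n_{k_n,a_n}$ converges uniformly to $\Phi$.

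Write $F_n=F^n_{k_n,a_n}$ and $w=s+it$, and set
\begin{equation*}
\omega_n=\overline{k_n}/\rho_n,\qquad \psi_n(w)=\phi_n^{-1}(\omega_nw),\qquad\theta_n(w)=\rho_nt+\arg a_n .
\end{equation*}
Then
\begin{equation}\label{E:exp}
F_n\circ\psi_n=e^{\rho_ns+i\theta_n}.
\end{equation}
The maps $\psi_n$ satisfy \eqref{E:energy}. By Lemma \ref{L:osc} with $K_0=1$, applied to their coordinates, they are locally equicontinuous. So we may assume that $\omega_n\to\omega$ and that $\psi_n\to\psi$ locally uniformly and weakly in $H^1_{loc}$. By \eqref{E:koebe}, $\psi(w)-\omega w\to0$ at infinity.

The limit $\psi$ also satisfies \eqref{E:energy}. For continuous $g$ with compact support this follows from weak lower semicontinuity. It then holds for all Borel $g\ge0$, since it is an inequality between two Radon measures.

We claim that
\begin{equation}\label{E:claim}
\partial_t\psi=\mathcal I(\psi)\,\partial_s\psi\quad\text{a.e.}
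\end{equation}
To prove it we first find the equation satisfied by $\psi_n$. Let $\mu_n$ be the coefficient in \eqref{E:beltrami} for $\gamma_n$. By \eqref{E:iso} and \eqref{E:beltrami}, at a.e. point
\begin{equation*}
DF_n\,\xi=q(\xi)+\mu_n\overline{q(\xi)},\qquad\xi\in\R^2,
\end{equation*}
where $q:\R^2\to\C$ is a real-linear isomorphism with $q(\mathcal I\xi)=iq(\xi)$. If $DF_n\,\xi=y$, then $q(\xi)=(y-\mu_n\overline y)/(1-|\mu_n|^2)$. By \eqref{E:exp}, $DF_n\,\partial_s\psi_n$ and $DF_n\,\partial_t\psi_n$ are the same positive multiple of $e^{i\theta_n}$ and $ie^{i\theta_n}$. Therefore
\begin{equation*}
q(\partial_t\psi_n)=\beta(\mu_n(\psi_n),\theta_n)\,q(\partial_s\psi_n),\qquad \beta(\mu,\theta)=i\,\frac{1+\mu e^{-2i\theta}}{1-\mu e^{-2i\theta}} .
\end{equation*}
Define the matrix $M(\A,h,\theta)=(\re\beta)\I+(\im\beta)\mathcal I$, where $\mu$ and $\mathcal I$ are computed from $\A$ and $h$. It is a smooth function of the positive definite matrix $\A$, the real number $h$ and the angle $\theta$. We have shown that
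\begin{equation}\label{E:laminate}
\partial_t\psi_n=M\big(\A(\psi_n),h_n(\psi_n),\theta_n\big)\,\partial_s\psi_n .
\end{equation}
Since $|\mu|<1$, the mean of $\beta$ in $\theta$ is $i$. Hence, whatever the value of $h$,
\begin{equation}\label{E:mean}
\fint_0^{2\pi}M(\A,h,\theta)\,d\theta=\mathcal I .
\end{equation}

Fix $\chi\in C_0^\infty(\R^2)$. Let $\Gamma(z,\theta)$ be any smooth matrix that is $2\pi$-periodic in $\theta$, and let $\Gamma_0(z)$ be its mean in $\theta$. We show that
\begin{equation}\label{E:average}
\int\chi\,\Gamma(\psi_n,\theta_n)\,\partial_s\psi_n\longrightarrow\int\chi\,\Gamma_0(\psi)\,\partial_s\psi .
\end{equation}
Write $\Gamma-\Gamma_0=\partial_\theta Y$ with $Y$ smooth and periodic, and set $Y_n=\rho_n^{-1}Y(\psi_n,\theta_n)$. Because $\theta_n$ does not depend on $s$, on the support of $\chi$ we have
\begin{equation*}
\partial_tY_n=(\Gamma-\Gamma_0)(\psi_n,\theta_n)+O(|D\psi_n|/\rho_n),\qquad\partial_sY_n=O(|D\psi_n|/\rho_n).
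\end{equation*}
Since $\psi_n$ is bounded in $H^1_{loc}$, it follows that
\begin{align*}
\int\chi\,(\Gamma-\Gamma_0)(\psi_n,\theta_n)\,\partial_s\psi_n&=\int\chi\,(\partial_tY_n\,\partial_s\psi_n-\partial_sY_n\,\partial_t\psi_n)+O(\rho_n^{-1})\\
&=-\int Y_n\,(\partial_t\chi\,\partial_s\psi_n-\partial_s\chi\,\partial_t\psi_n)+O(\rho_n^{-1})=O(\rho_n^{-1}).
\end{align*}
Also $\Gamma_0(\psi_n)\to\Gamma_0(\psi)$ locally uniformly, and \eqref{E:average} follows.

It remains to replace the matrix in \eqref{E:laminate} by a smooth one. Let $B$ be a disc containing the images of the support of $\chi$ under $\psi$ and all the $\psi_n$. For a Borel matrix $X(z,\theta)$ that is continuous in $\theta$, set
\begin{equation*}
[X]=\Big(\int_B\sup_\theta|X(z,\theta)|^2K(z)\,dz\Big)^{1/2}.
\end{equation*}
By \eqref{E:energy},
\begin{equation}\label{E:bracket}
\Big|\int\chi\,X(\psi_n,\theta_n)\,\partial_s\psi_n\Big|\le C[X],
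\end{equation}
where $C$ depends only on $\chi$ and $\lambda$. The same bound holds for $\psi$ when $X$ does not depend on $\theta$.

Given $\e>0$, choose $L$ so that $\int_{B\cap\{K>L\}}K\le\e^2$. Put $h_n'=h_n1_{\{K\le L\}}$ and $h'=h1_{\{K\le L\}}$, and let
\begin{equation*}
M_n(z,\theta)=M(\A(z),h_n'(z),\theta),\qquad M_\infty(z,\theta)=M(\A(z),h'(z),\theta).
\end{equation*}
By \eqref{E:laminate}, the vector $\partial_t\psi_n-M_n(\psi_n,\theta_n)\partial_s\psi_n$ vanishes where $K(\psi_n)\le L$. Elsewhere it is at most $N|D\psi_n|$, because there $M_n=M(\A,0,\theta)$. By \eqref{E:energy}, its integral against $\chi$ is at most $C\e$, with $C$ independent of $L$.

The functions $h_n'$ are uniformly bounded and converge a.e. to $h'$. So $[M_n-M_\infty]\to0$ by dominated convergence. Replacing $\A$ and $h'$ in the definition of $M_\infty$ by mollifications, and using dominated convergence again, we find a smooth $\Gamma$ with $[\Gamma-M_\infty]\le\e$. By \eqref{E:mean}, also $[\Gamma_0-\mathcal I]\le\e$. Combining these estimates with \eqref{E:average} and \eqref{E:bracket}, we obtain
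\begin{equation*}
\Big|\int\chi\,\big(\partial_t\psi-\mathcal I(\psi)\partial_s\psi\big)\Big|\le C\e .
\end{equation*}
Since $\e$ and $\chi$ are arbitrary, \eqref{E:claim} is proved.

By \eqref{E:claim} and \eqref{E:ell},
\begin{equation*}
\det D\psi=\sigma(\psi)^{-1}\A(\psi)\J\partial_s\psi\cdot\J\partial_s\psi\ge N^{-1}|D\psi|^2 .
\end{equation*}
Thus $\psi$ is quasiregular and nonconstant. By \eqref{E:iso}, $\Phi\circ\psi$ is an entire function, and its behavior at infinity shows that $\Phi(\psi(w))=\omega w$. For $|z|\le1$ the point $w=\overline{\omega_n}\phi_n(z)$ lies in $\overline B_4$, and
\begin{equation*}
\Phi(z)-\phi_n(z)=\Phi(\psi_n(w))-\omega_nw .
\end{equation*}
So $\phi_n\to\Phi$ uniformly on $\overline B_1$, and hence on $\C$ by the maximum principle.
\end{proof}

We can now let $n$ tend to infinity. Define
\begin{equation*}
\Sigma=\Big\{z:\ \sup_{\rho\le1}\fint_{B_\rho(z)}K<\infty\Big\}.
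\end{equation*}
This set has full measure and contains $\{|z|>1\}$.

Let $F^n_{k,a}=u_n+iv_n$ with $|a|=1$. By \eqref{E:koebe}, $|F^n_{k,a}|\le e^{|k|(|z|+3)}$. Test the equation with $\zeta^2u_n$, where the cutoff $\zeta$ equals $1$ on a disc containing $B_1$. Since $\gamma_n=\I$ where $\nabla\zeta\ne0$, we find that $u_n$ is bounded in $H^1_{loc}$, locally uniformly in $k$. Moreover, $|\nabla v_n|\le NK^{1/2}|\nabla u_n|$. By Lemma \ref{L:osc} and \eqref{E:FW}, the functions $W_n^\pm(\cdot,k)$ are equicontinuous at each point of $\Sigma$, locally uniformly in $k$.

By \eqref{E:rough}, $W_n^\pm$ and $1/W_n^\pm$ are locally uniformly bounded in $(z,k)$. By \eqref{E:dbar} and the Cauchy--Pompeiu formula, the functions $W_n^\pm(z,\cdot)$ are locally equicontinuous, uniformly for bounded $z$.

A diagonal argument over a countable dense subset of $\Sigma\times\C$ now gives a subsequence and functions $W^\pm=e^{\delta^\pm}$ on $\Sigma\times\C$ such that
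\begin{equation}\label{E:conv}
\delta_n^\pm(z_n,\cdot)\to\delta^\pm(z,\cdot)\ \text{ locally uniformly, whenever } z_n\to z\in\Sigma .
\end{equation}
Here the logarithms converge because they all vanish at $k=0$. We may also assume that $\tau_n\to\tau$ weak-$*$ in $L^\infty$ on each disc. Then, for $z\in\Sigma$, the limits satisfy \eqref{E:dbar} in the sense of distributions, and so they are in $W^{1,p}_{loc}$ as functions of $k$ for all $p<\infty$. By Lemma \ref{L:asymp} and \eqref{E:delta},
\begin{equation}\label{E:asymp}
\delta^\pm(z,k)=k\,\Phi(z)+o(|k|)\quad\text{as }k\to\infty,\qquad z\in\Sigma .
\end{equation}

Define $F_{k,a}=u+iv$ on $\Sigma$ by \eqref{E:FW}, so that $F^n_{k,a}\to F_{k,a}$ pointwise on $\Sigma$. We have $u_n\rightharpoonup u$ in $H^1_{loc}$ and $\gamma_n\to\gamma$ in $L^2_{loc}$. Hence $v\in W^{1,1}_{loc}$, and \eqref{E:CR} holds for the unbounded matrix $\gamma$. For $|z|>1$, the function $e^{-kz}F_{k,a}$ is holomorphic and takes the value $a$ at infinity. We arrange that all of this holds for $\wt\gamma_n$ along the same subsequence. Set
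\begin{equation*}
T=\wt\Phi^{-1}\circ\Phi .
\end{equation*}

\begin{lemma}\label{L:exterior}
We have $\tau=\wt\tau$ a.e., and $T$ is the identity outside $\Omega$.
\end{lemma}

\begin{proof}
Fix $k$ and $a$, and drop them from the notation. The restrictions of $\re F^n$ to $\partial B_2$ are smooth and converge uniformly. Let $G_n$ be $\wt\gamma_n$-holomorphic in $B_2$, with $\re G_n=\re F^n$ on $\partial B_2$ and $\im G_n(3/2)=\im F^n(3/2)$. By Lemma \ref{L:reduction},
\begin{equation}\label{E:GF}
\re(G_n-F^n)\to0\quad\text{in }L^2(B_2\setminus\Omega).
\end{equation}
In the annulus $1<|z|<2$ the function $G_n-F^n$ is holomorphic, so it tends to zero locally uniformly there. Therefore $G_n-\wt F^n\to F-\wt F$ locally uniformly in this annulus.

Suppose that $F-\wt F$ does not vanish identically for $|z|>1$. Choose $r\in(1,2)$ so that it has no zeros on $\partial B_r$. Since $e^{-kz}(F-\wt F)$ is holomorphic for $|z|>1$ and vanishes at infinity, the winding number of $F-\wt F$ along $\partial B_r$ is negative. The same is then true of $G_n-\wt F^n$ for large $n$. This is impossible, because $G_n-\wt F^n$ is $\wt\gamma_n$-holomorphic in $B_2$.

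Thus $F=\wt F$ for $|z|>1$. By the maximum principle, $\re(G_n-\wt F^n)\to0$ uniformly in $B_{3/2}$. With \eqref{E:GF}, this gives $\re F=\re\wt F$ a.e. outside $\Omega$.

Apply this for $a=1$, $a=i$ and a countable dense set of $k$. It follows that $W^+(z,\cdot)=\wt W^+(z,\cdot)$, and hence $\delta^+(z,\cdot)=\wt\delta^+(z,\cdot)$, for a.e. $z\notin\Omega$. Since $W^+$ has no zeros, \eqref{E:dbar} gives $\tau=\wt\tau$. By \eqref{E:asymp}, $\Phi=\wt\Phi$ a.e. outside $\Omega$. By continuity, this holds everywhere outside $\Omega$.
\end{proof}

\begin{lemma}\label{L:interior}
If $z$ and $T(z)$ are in $\Sigma$, then $\delta^\pm(z,k)=\wt\delta^\pm(T(z),k)$ for all $k$.
\end{lemma}

\begin{proof}
Fix the sign, omit it from $\delta$, and let $k_0\ne0$. By \eqref{E:rough}, the continuous map $w\mapsto\wt\delta_n(w,k_0)$ stays within $3|k_0|$ of $w\mapsto k_0w$. It is therefore onto, and there is a bounded sequence $w_n$ with $\wt\delta_n(w_n,k_0)=\delta(z,k_0)$.

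Along a subsequence, $w_n\to w$ and $\wt\delta_n(w_n,\cdot)$ converges locally uniformly to a function $\delta^*$. This uses only equicontinuity in $k$, so $w$ need not be in $\Sigma$. By Lemma \ref{L:exterior}, $e^{\delta^*}$ solves \eqref{E:dbar} with the same $\tau$ as $e^{\delta(z,\cdot)}$. By Lemma \ref{L:asymp}, $\delta^*(k)=k\,\wt\Phi(w)+o(|k|)$.

The difference $g=\delta(z,\cdot)-\delta^*$ vanishes at $0$ and at $k_0$, and
\begin{equation*}
|\partial_{\overline k}g|=|\tau|\,\big|e^{-2i\im\delta(z,\cdot)}-e^{-2i\im\delta^*}\big|\le2|\tau||g| .
\end{equation*}
Given $R$, let $\ell$ be the Cauchy transform of $1_{B_{2R}}\,\partial_{\overline k}g/g$, where the quotient is defined as zero when $g=0$. Then $\ell$ is continuous and $e^{-\ell}g$ is holomorphic in $B_{2R}$.

If $\Phi(z)\ne\wt\Phi(w)$, then $g(k)=(\Phi(z)-\wt\Phi(w))k+o(|k|)$ has winding number one along $\partial B_R$ for large $R$. So $g$ has only one zero in $B_R$, a contradiction. Thus $w=T(z)$, which is in $\Sigma$. By \eqref{E:conv}, $\wt\delta(T(z),k_0)=\delta(z,k_0)$.
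\end{proof}

To finish the proof of Theorem \ref{T:1}, write $F=F_{1,1}=u+iv$ and $\wt F_{1,1}=\wt u+i\wt v$. By Lemma \ref{L:interior} and \eqref{E:FW}, $u=\wt u\circ T$ and $v=\wt v\circ T$ a.e. We claim that
\begin{equation}\label{E:chain}
\nabla u=DT^\top(\nabla\wt u)\circ T,\qquad\nabla v=DT^\top(\nabla\wt v)\circ T\quad\text{a.e.}
\end{equation}
The second identity needs an argument, since $\wt v$ is only in $W^{1,1}_{loc}$. In any disc, $\wt v$ and its gradient agree with a $C^1$ function $y$ and its gradient outside a set $Z$ of arbitrarily small measure \cite[Chapter 6]{EG}. The Sobolev functions $v$ and $y\circ T$ agree a.e. on the preimage under $T$ of the complement of $Z$ in that disc, so their gradients agree a.e. there. Since $T^{-1}$ preserves null sets, \eqref{E:chain} follows.

Let $\gamma'=(T^{-1})_*\wt\gamma$. From \eqref{E:chain}, \eqref{E:CR} for $\wt\gamma$ and the identity $DT^\top\J\,DT=(\det DT)\J$, we get $\nabla v=\J\gamma'\nabla u$. Hence
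\begin{equation*}
(\gamma-\gamma')\nabla u=0\quad\text{a.e.}
\end{equation*}
Both $\Phi_*\gamma$ and $\Phi_*\gamma'=\wt\Phi_*\wt\gamma$ are pointwise linear combinations of $\I$ and $\J$. A matrix of that form is either zero or invertible, so the same is true of $\gamma-\gamma'$ at a.e. point. It only remains to show that $\nabla u\ne0$ a.e.

Suppose that $\nabla u=0$ on a subset of $B_R$ of positive measure. By \eqref{E:CR}, $DF=0$ a.e. on this set. The $C^1$ approximation used above and Sard's theorem give a compact set $Z\subset B_R\cap\Sigma$ with $|Z|>0$ and $|F(Z)|=0$. Let $O$ be an open set containing $F(Z)$, and let
\begin{equation*}
O'=\{w\in B_{R+3}:\ e^w\in O\},
\end{equation*}
so that $|O'|\le C|O|$. We have $F^n_{1,1}=e^{\phi^n_{1,1}}\to F$ pointwise on $Z$. With $\psi_n=(\phi^n_{1,1})^{-1}$, Fatou's lemma gives
\begin{equation*}
|Z|\le\liminf_{n\to\infty}|\psi_n(O')|=\liminf_{n\to\infty}\int_{O'}\det D\psi_n .
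\end{equation*}
By \eqref{E:energy} and Proposition \ref{P:1}(ii), the right side tends to zero with $|O|$. This is a contradiction.

Thus $\gamma=\gamma'$ a.e., that is, $\wt\gamma=T_*\gamma$. Taking symmetric and skew-symmetric parts gives $\wt\A=T_*\A$ and $\wt h\circ T=h$. If $\A$ and $\wt\A$ are scalar, then $\Phi$, $\wt\Phi$ and $T$ are the identity. This proves Theorem \ref{T:1}.

\section{Proof of Theorem \ref{T:2}}\label{S:3}

Since only the boundary values matter, we may assume that $f$ and $\varphi$ vanish outside a neighborhood of $\partial B_2$ in which $\gamma_n=\I$ for all $n$. The solutions $u_n$ with boundary values $f$ are then bounded in $H^1(B_2)$, and
\begin{equation}\label{E:DN2}
\Lambda_{\gamma_n}(f,\varphi)=\int_{B_2}\nabla u_n\cdot\nabla\varphi .
\end{equation}
Fix an integer $m$. For $1<r<2$, set
\begin{equation*}
a_n(r)=\fint_0^{2\pi}u_n(re^{i\theta})e^{-im\theta}\,d\theta,\qquad q_n=ra_n'-im\kappa_na_n .
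\end{equation*}
The functions $a_n$ are bounded in $H^1(1,2)$. Testing the equation with $\chi(r)e^{-im\theta}$, where $\chi\in C_0^\infty(1,2)$, gives
\begin{equation}\label{E:ode}
q_n'=m^2a_n/r-im\kappa_na_n' .
\end{equation}

If $m=0$, then $q_n$ is constant. Testing with a radial cutoff equal to $1$ near $\overline B_1$ shows that this constant is zero. So $a_n$ equals the mean of $f$ over $\partial B_2$.

Let $m\ne0$ and $\nu_n=\|\kappa_n\|_{L^2(1,2)}$, which tends to infinity. Near $r=2$, the function $q_n=ra_n'$ is bounded in $L^2$. So \eqref{E:ode} gives $\|q_n\|_{L^\infty(1,2)}\le C(1+\nu_n)$. On the interval $I=(1,1+\delta)$, the definition of $q_n$ now yields
\begin{equation*}
\|\kappa_n\|_{L^2(I)}\,\inf_I|a_n|\le\|\kappa_na_n\|_{L^2(I)}\le C+C\sqrt\delta\,(1+\nu_n),
\end{equation*}
with $C$ independent of $\delta$. Since $\kappa$ is bounded outside $I$, we have $\|\kappa_n\|_{L^2(I)}/\nu_n\to1$. Also, the oscillation of $a_n$ over $I$ is at most $C\sqrt\delta$. Hence
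\begin{equation}\label{E:short}
\limsup_{n\to\infty}|a_n(1+\delta)|\le C\sqrt\delta .
\end{equation}

Let $\wt u_l$ and $\wt a_l$ be the corresponding functions for a second choice of $\A$ and $h$, possibly the same one. For large $n$ and $l$, we have $\kappa_n=\kappa_l=\kappa$ on $(1+\delta,2)$. Then $(a_n-\wt a_l)(r)e^{im\theta}$ solves a real uniformly elliptic equation in the annulus $1+\delta<r<2$ and vanishes on the outer circle. By the maximum principle and \eqref{E:short},
\begin{equation*}
\limsup_{n,l\to\infty}\ \sup_{1+\delta\le r\le2}|a_n(r)-\wt a_l(r)|\le C\sqrt\delta .
\end{equation*}
Since $\delta$ is arbitrary, every Fourier mode of $u_n-\wt u_l$ tends to zero for $1<r<2$. Thus $u_n-\wt u_l\rightharpoonup0$ in $H^1(B_2\setminus\overline B_1)$ as $n,l\to\infty$. By \eqref{E:DN2},
\begin{equation*}
\Lambda_{\gamma_n}(f,\varphi)-\Lambda_{\wt\gamma_l}(f,\varphi)\to0 .
\end{equation*}
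Taking the two choices equal shows that the limit exists. Taking them different shows that it does not depend on $\A$ or $h$. This proves Theorem \ref{T:2}.

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{ALP1} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations \textbf{30} (2005), 207--224.

\bibitem{ALP2} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{The borderlands of invisibility and visibility in Calder\'on's inverse problem}, Anal. PDE \textbf{9} (2016), 43--98; arXiv:1109.2749.

\bibitem{AP} K. Astala, L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.

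\bibitem{BU} R. Brown, G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations \textbf{22} (1997), 1009--1027.

\bibitem{C} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{CY} J. Cheng, M. Yamamoto, \emph{Determination of two convection coefficients from Dirichlet to Neumann map in the two-dimensional case}, SIAM J. Math. Anal. \textbf{35} (2004), 1371--1393.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

\bibitem{EH} L. Escauriaza, S. Hofmann, \emph{Kato square root problem with unbounded leading coefficients}, Proc. Amer. Math. Soc. \textbf{146} (2018), 5295--5310.

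\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{FS} C. Fefferman, E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem{IUY} O. Imanuvilov, G. Uhlmann, M. Yamamoto, \emph{Partial Cauchy data for general second-order elliptic operators in two dimensions}, arXiv:1010.5791.

\bibitem{Li} Y. Li, K.-J. Zhu, Y.-G. Peng, et al., \emph{Thermal meta-device in analogue of zero-index photonics}, Nature Materials \textbf{18} (2019), 48--54.

\bibitem{Mu} S. M\"uller, \emph{Higher integrability of determinants and weak convergence in $L^1$}, J. Reine Angew. Math. \textbf{412} (1990), 20--34.

\bibitem{Mur} F. Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{5} (1978), 489--507.

\bibitem{N} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. \textbf{143} (1996), 71--96.

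\bibitem{NRT} A. Nachman, I. Regev, D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. \textbf{220} (2020), 395--451.

\bibitem{OAI} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak, A. Zlato\v s, \emph{On divergence-free drifts}, J. Differential Equations \textbf{252} (2012), 505--540.

\bibitem{Su} M. D. Surnachev, \emph{On the uniqueness of a solution to a stationary convection-diffusion equation with a generalized divergence-free drift}, arXiv:1706.00389.

\bibitem{Sy} J. Sylvester, \emph{An anisotropic inverse boundary value problem}, Comm. Pure Appl. Math. \textbf{43} (1990), 201--232.

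\bibitem{Ta} A. Tamasan, \emph{On the scattering for the $\bar\partial$-equation and reconstruction of convection terms}, arXiv:math/0403468.

\bibitem{Z} V. V. Zhikov, \emph{Remarks on the uniqueness of a solution of the Dirichlet problem for second-order elliptic equations with lower-order terms}, Funct. Anal. Appl. \textbf{38} (2004), 173--183.

\bibitem{Loc} \emph{The planar Calder\'on problem with local boundary measurements}, preprint, arXiv:2612.41631.

\end{thebibliography}

\end{document}
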